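# Regularization of singular hermitian metrics on vector bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Demailly's regularization theorem to vector bundles. On a compact Kähler manifold, every Griffiths semipositive singular hermitian metric is an increasing limit of hermitian metrics that are smooth outside subvarieties, have the same square integrable holomorphic germs, and lose an arbitrarily small amount of positivity. We deduce a Nakai–Moishezon type criterion for the existence of smooth Griffiths positive metrics. On projective surfaces we also obtain approximation by metrics with analytic singularities.

## 1. Introduction

Much of the usefulness of singular metrics on line bundles comes from Demailly's regularization theorems [Dem1, Dem2, Dem3]. In the form given in [DPS], they replace a positive singular metric by one that is smooth outside a subvariety, has the same multiplier ideal, and is positive up to an arbitrarily small error. The singular metrics on vector bundles of Berndtsson and Păun [BP] can be regularized in a chart [BP, R] and on Stein manifolds [DNWZ], but on compact manifolds some regularity has often had to be assumed. Approximating sequences are part of the definitions in [dC, IM], and the Chern currents of [LRRS] require a small degeneracy locus. Those of Lärkäng, Raufi, Sera and Wulcan [LRSW], the starting point of this work, require analytic singularities. Here we prove a global regularization theorem in every rank, with no assumption on the singularities.

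Let $X$ be a connected compact complex manifold of dimension $n$ with a hermitian form $\omega$, and let $E\to X$ be a holomorphic vector bundle of rank $r$. We write $dd^c=(i/2\pi)\partial\bar\partial$. Let $h$ be a singular hermitian metric on $E$, always with $\det h^*\not\equiv0$. For a continuous real $(1,1)$-form $\gamma$ on $X$ we write $\Theta_h\ge\gamma$ if $\log|\xi|^2_{h^*}$ is quasiplurisubharmonic (qpsh) on the total space of $E^*$ and
$$dd^c\log|\xi|^2_{h^*}\ge\gamma .$$
For smooth $h$ this is the usual curvature bound in the sense of Griffiths. We call $h$ *strictly positive* if $\Theta_h\ge\varepsilon\omega$ for some $\varepsilon>0$.

Let $\nu(h,x)$ be the largest Lelong number of $\log|\xi|^2_{h^*}$ at a point of $E^*_x\setminus0$. It is at most the Lelong number of $\log\det h^*$ at $x$. Let $\mathcal E(h)$ be the sheaf of holomorphic sections $s$ for which $|s|_h^2$ is locally integrable.

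**Theorem 1.1.** *Let $(X,\omega)$ be a compact Kähler manifold and let $h$ be a singular hermitian metric on $E$ with $\Theta_h\ge\gamma$. Then there are singular hermitian metrics $h_k$ on $E$ and proper subvarieties $Z_k\subset X$, $k\ge1$, such that*

1. *$h_k$ is smooth outside $Z_k$ and grows at most like a negative power of the distance to $Z_k$;*
2. *$h_k$ increases to $h$ at every point;*
3. *$\Theta_{h_k}\ge\gamma-\omega/k$;*
4. *$\mathcal E(h_k^{\otimes m})=\mathcal E(h^{\otimes m})$ for $1\le m\le k$, $\det h/\det h_k\to1$ in $L^p$ for every $p<\infty$, and $\nu(h_k,\cdot)\to\nu(h,\cdot)$ uniformly.*

For $r=1$ this is essentially [DPS, Theorem 2.3]. In higher rank one can apply Demailly's method to $\mathcal O_{\mathbf P(E)}(1)$ or to the symmetric powers of $E$, see [Liu], but the result is only a Finsler metric. Positivity of Finsler metrics is a strictly weaker notion, since ample bundles need not be Griffiths positive [DX, OA]. The difficulty is that the operations used for line bundles, namely roots of Bergman kernels, maxima and Kiselman's infimum, do not preserve hermitian forms; cf. Pingali's appendix to [DK].

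The first step towards Theorem 1.1 needs no Kähler assumption.

**Theorem 1.2.** *Let $X$ be a compact complex manifold and assume that $\Theta_h\ge\gamma$. Then there are smooth hermitian metrics $h_k$ increasing to $h$ such that*
$$\Theta_{h_k}\ge\gamma-(A\lambda_k+\varepsilon_k)\omega .$$
*Here $\lambda_k$ are continuous functions decreasing to $\nu(h,\cdot)$, $\varepsilon_k\to0$, and $A$ depends only on $X,\omega,E$ and $\gamma$.*

If the Lelong numbers vanish, the loss tends uniformly to zero by Dini's theorem. Theorem 1.2 is due to Demailly [Dem1, Dem3] for line bundles. Continuous metrics on vector bundles were regularized by Mourougane [Mo].

As an application we characterize Griffiths positivity in the manner of the criteria of Păun [P] and Demailly–Păun [DP] for $(1,1)$-classes. Khare and Pingali [KP] suggested that a phenomenon of this kind could be relevant to Griffiths' problem.

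**Theorem 1.3.** *A holomorphic vector bundle $E$ on a projective manifold $X$ has a smooth Griffiths positive metric if and only if, for every irreducible subvariety $V\subseteq X$ of positive dimension, the pullback of $E$ to some projective resolution of $V$ has a strictly positive singular hermitian metric.*

Following [LRSW], we say that $h$ has *analytic singularities* if, locally on $E^*\setminus0$, we have $\log|\xi|^2_{h^*}=c\log\sum|f_j|^2+O(1)$ with $c>0$ and finitely many holomorphic $f_j$.

**Theorem 1.4.** *Let $X$ be a projective surface and assume that $\Theta_h\ge\gamma$. Then there are hermitian metrics $h_k$ with analytic singularities such that $\Theta_{h_k}\ge\gamma-\omega/k$ and $h_k^*\to h^*$ in $L^1$.*

The proof of Theorem 1.1 has two ingredients. First, we carry out the averaging of [Dem3] on the bundle of frames of $E^*$ instead of on $X$. This is linear in $h^*$, and the errors are small relative to the averaged metric however degenerate $h^*$ is. Second, we let the radius of the average be a function $e^{\tau}$ on $X$. If the radius is small enough for the approximate Lelong numbers to be $O(c)$, the additional loss is of the order of $c$ times the negative part of $dd^c\tau$. Using non-pluripolar Monge–Ampère masses we find such a $\tau$ with $dd^c\tau\ge-o(1/c)\,\omega$.

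Section 2 collects background material. The averages are studied in Section 3, where Theorem 1.2 is proved, and the radius is constructed in Section 4. Theorems 1.1, 1.3 and 1.4 are proved in Sections 5, 6 and 7. Section 8 contains examples and open questions.

## 2. Preliminaries

### 2.1. Negative metrics

We mostly work with $F=E^*$ and $g=h^*$. A *$\gamma$-negative metric* on $F$ is a function $|\xi|_g^2$ on the total space that is a semidefinite hermitian form on each fiber and has a qpsh logarithm with $dd^c\log|\xi|^2_g\ge\gamma$. It is *strictly* $\gamma$-negative if it is $(\gamma+\varepsilon\omega)$-negative for some $\varepsilon>0$.

We identify real $(1,1)$-forms with hermitian forms so that $(dd^cu)(\eta)=\partial_\eta\bar\partial_\eta u$. A smooth metric, given in a holomorphic frame by $|v|^2=v^*Gv$, is $\gamma$-negative if and only if
$$R_\eta(G):=\partial_\eta\bar\partial_\eta G-\bar\partial_\eta G\,G^{-1}\partial_\eta G\ \ge\ \gamma(\eta)\,G$$
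for all tangent vectors $\eta$. Taking the trace gives $dd^c\log\det G\ge r\gamma$.

For smooth positive functions $f_1,f_2$ we have
$$(f_1+f_2)\,dd^c\log(f_1+f_2)\ge f_1\,dd^c\log f_1+f_2\,dd^c\log f_2. \tag{2.1}$$
More generally, the inequality $dd^c\log f\ge\gamma$ is preserved by sums, and by integrals of locally bounded families.

**Lemma 2.1.** *Let $Z\subset X$ be a proper subvariety. A $\gamma$-negative metric on $F|_{X\setminus Z}$ that is bounded above extends to a $\gamma$-negative metric on $F$. An inequality between metrics with qpsh logarithms that holds almost everywhere holds everywhere.*

*Proof.* The logarithm extends as a qpsh function with the same curvature bound. If $u$ is qpsh, then $e^{u(x)}$ is the limit of the means of $e^u$ over small balls centered at $x$. Apply this to $u=\log|v|^2_g$, where $v$ is constant in a local frame. Means preserve hermitian forms and inequalities, so both claims follow. ∎

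### 2.2. Results on plurisubharmonic functions

Let $\mathbb B$ be the unit ball of $\mathbf C^N$. In (B)–(D), $(X,\omega)$ is compact Kähler and $\theta$ is a Kähler form.

**(A)** [Hör, Theorem 4.4.5]. If $w\le0$ is psh on $e^2\mathbb B$ and $\max_{\overline{\mathbb B}}w\ge-1$, then $\int_{\mathbb B}e^{-w/2}\le C_N$.

**(B)** [Ki]. If $\Psi(x,\log|\sigma|)$ is $\theta$-psh on $X\times\{0<|\sigma|<e^{t_0}\}$, then $\inf_{t<t_0}\Psi(x,t)$ is $\theta$-psh or identically $-\infty$.

**(C)** Let $m(u)=\int_X\langle(\theta+dd^cu)^n\rangle$ be the non-pluripolar mass. If $u\le v$ are $\theta$-psh, then $m(u)\le m(v)$ [WN]. If moreover $b>1$ and $b^nm(u)>(b^n-1)m(v)$, then there is a $\theta$-psh function $w$ with $w+(b-1)v\le bu$ [DDL, Lemma 4.3].

**(D)** [Dem2, Proposition 3.7 and its proof]. Let $u$ be $\varepsilon\omega$-psh and let $a>0$. There are a constant $C'$ and a $2\varepsilon\omega$-psh function $v\le0$ with analytic singularities, smooth outside its polar set, such that
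$$v(x)\le\sup_{B(x,e^t)}u-at+C',\qquad x\in X,\ t\le0 .$$

## 3. Averaging on the frame bundle, proof of Theorem 1.2

Let $g$ be a $\gamma$-negative metric on $F$, and fix a smooth metric $g^0$ on $F$. In this section constants depend only on $X,\omega,E,\gamma$ and on auxiliary choices that are independent of $g$.

### 3.1. Construction

Let $p:Y\to X$ be the bundle of frames $y:\mathbf C^r\to F_x$, with its right action of $GL_r$. The Atiyah bundle $T=TY/GL_r$ is a holomorphic vector bundle on $X$ of rank $N=n+r^2$, and $T_yY=T_{p(y)}$. Give $T$ a smooth hermitian metric such that the image in $TX$ of each unit ball contains the ball of radius $2$.

Fix finitely many charts with frames of $F$ that cover $X$ and extend to slightly larger sets. Over the $j$th chart, $Y$ has coordinates $(z,\alpha)\in\mathbf C^n\times GL_r$, and $T$ is trivialized by $(dz,d\alpha\,\alpha^{-1})$. Put
$$L_j(y,y')=(z'-z,\ \alpha'\alpha^{-1}-I)\in T_{p(y)},\qquad L(y,y')=\sum_j\theta_j(p(y))L_j(y,y'),$$
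where $\theta_j$ is a partition of unity. The map $L$ is invariant under the diagonal action of $GL_r$ and holomorphic in $y'$, and its differential at $y'=y$ is the identity. Hence $L(y,\cdot)$ has an inverse $\exp_y$ on a ball in $T_{p(y)}$ whose radius is independent of $y$. The map $\exp_y(\zeta)$ is smooth, holomorphic in $\zeta$, and equivariant in $y$.

For $\xi=yv\in F_x$ let $P_\zeta\xi=\exp_y(\zeta)v$. By equivariance this defines a linear isomorphism $P_\zeta:F_x\to F_{x(\zeta)}$, where $x(\zeta)=p(\exp_y\zeta)$. For $\xi\ne0$, the map $\zeta\mapsto P_\zeta\xi$ is a holomorphic submersion into the total space of $F$.

Let $\chi\ge0$ be a smooth radial function with integral $1$ and support in $\mathbb B$. Fix a sufficiently negative $t_0$, and for $t\le t_0$ define
$$|\xi|^2_{g_t}=e^{Ke^t}\int_{T_x}|P_{e^t\zeta}\xi|_g^2\,\chi(\zeta), \tag{3.1}$$
where the constant $K$ will be chosen below. These are positive definite hermitian forms. The substitution $y'=\exp_y(e^t\zeta)$ shows that they are smooth in $(x,t)$. Inside the integral, $e^t$ can be replaced by any $\sigma\in\mathbf C$ with $|\sigma|=e^t$.

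### 3.2. Approximate Lelong numbers

Choose $K_0\ge1$ such that $\log|P_\zeta\xi|^2_g+(K_0-1)|\zeta|^2$ is psh in $\zeta$ for all $\xi\neq0$, and set
$$M(\xi,t)=\max_{|\zeta|\le e^t}\big(\log|P_\zeta\xi|_g^2+K_0|\zeta|^2\big),\qquad \lambda(x,t)=\tfrac14\max_{\xi\in F_x\setminus0}\big(M(\xi,t+2)-M(\xi,t)\big).$$
Then $M$ is convex and increasing in $t$, and $\lambda(x,t)\ge e^{2t}$.

If $y'$ is close to $y$, the image under $\exp_{y'}$ of a ball lies between the images under $\exp_y$ of two balls of almost the same radius. Thus $M$ is continuous in $\xi$, and $\lambda$ is continuous in $x$. As $t\to-\infty$, the function $(M(\xi,t+2)-M(\xi,t))/4$ decreases to the Lelong number of $\log|\cdot|_g^2$ at $\xi$. By compactness of the projectivized fiber,
$$\lambda(x,t)\searrow\nu(h,x)\quad\text{as }t\to-\infty. \tag{3.2}$$

Moreover $\lambda\le C$. Indeed, scale $g$ so that the qpsh function $\log(|\xi|^2_g/|\xi|^2_{g^0})$ on $\mathbf P(E)$ has supremum $0$. Its $L^1$-norm is then uniformly bounded. Hence $M(\xi,t_0)$ and $M(\xi,t_0+2)$ are bounded for $|\xi|_{g^0}=1$.

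**Lemma 3.1.** *Let $\xi\in F_x\setminus0$, $|\sigma|=e^t$, $\lambda=\lambda(x,t)$, and $u(\zeta)=\log|P_{\sigma\zeta}\xi|_g^2-M(\xi,t+2)$. Then $u\le0$ on $\mathbb B$, and*
$$\int_{\mathbb B}e^{-u/8\lambda}\le C,\qquad \big|\log|\xi|^2_{g_t}-M(\xi,t)\big|\le C. \tag{3.3}$$
*If $\Gamma$ is a bounded function on $\mathbb B$ with integral zero, then*
$$\Big|\int_{\mathbb B}|P_{\sigma\zeta}\xi|^2_g\,\Gamma(\zeta)\Big|\le C\lambda\,\sup|\Gamma|\;|\xi|^2_{g_t}. \tag{3.4}$$

*Proof.* The first estimate follows from (A), applied to $(u+K_0e^{2t}|\zeta|^2)/4\lambda$, and from $e^{2t}\le\lambda$. It gives $\int_{\mathbb B}|u|\le C\lambda$. Since $\lambda\le C$, Jensen's inequality now gives the second estimate. Finally, (3.4) follows from $\int e^u\Gamma=\int(e^u-1)\Gamma$ and $|e^u-1|\le|u|$. ∎

### 3.3. The curvature estimate

**Proposition 3.2.** *If $K$ is large, there are a constant $A$ and an increasing function $\delta(t)$, tending to $0$ as $t\to-\infty$, with the following properties for $t<t_0$.*

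1. *The metric $g_t$ with $t=\log|\sigma|$, regarded as a metric over $X\times\{0<|\sigma|<e^{t_0}\}$, satisfies*
$$dd^c\log|\xi|^2_{g_t}\ge\gamma-(A\lambda(x,t)+\delta(t))\,\omega .$$
2. *We have $0\le\partial_t\log|\xi|^2_{g_t}\le A\lambda(x,t)+\delta(t)$, and $g_t\searrow g$ as $t\to-\infty$.*
3. *If $v\neq0$ is constant in one of the fixed frames, then $|d_x\log|v|^2_{g_t}|\le Ce^{-t}$.*

*Proof.* Fix a point $(z_0,\sigma_0)$ in a chart and a unit tangent vector $(\eta,\beta)$. Put $\rho=|\sigma_0|=e^t$ and $\lambda=\lambda(z_0,t)$. We restrict to the line $z=z_0+s\eta$, $\sigma=\sigma_0+s\beta$. Subscripts $s,\bar s$ denote derivatives at $s=0$, and $R=R_{\partial/\partial s}$.

Identify $T_z$ with $\mathbf C^N$ by a unitary frame that is holomorphic to first order at $z_0$, with derivatives bounded independently of $z_0$. In the coordinates on $Y$,
$$\phi(s,\zeta):=\exp_{(z,I)}(\sigma\zeta)=(z,I)+\sigma B(z)\zeta+Q(z,\sigma\zeta).$$
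Here $B$ is invertible and $\bar\partial B(z_0)=0$. The map $Q(z,w)$ is smooth, holomorphic in $w$, and vanishes to second order at $w=0$. Consequently, for $\zeta\in2\mathbb B$,
$$\phi_s=(\eta,0)+O(\rho|\eta|+|\beta|),\qquad \phi_{\bar s}=O(\rho^2),\qquad \phi_{s\bar s}=O(\rho). \tag{3.5}$$
Let $\phi^0=\phi(0,\cdot)$ and write $\phi=\phi^0\circ\kappa$. The first and second derivatives of $(\phi^0)^{-1}$ are $O(1/\rho)$, so
$$a:=\kappa_s=O(1/\rho),\qquad b:=\kappa_{\bar s}=O(\rho),\qquad b':=\kappa_{s\bar s}=O(1).$$
These vector fields are holomorphic in $\zeta$, so their derivatives satisfy the same bounds on $\mathbb B$.

Let $f(\zeta)$ be the matrix of $g$ in the frame $\phi^0(\zeta)$. The integral in (3.1) has matrix $G$, which we compare with an average $\hat G$ over holomorphic discs:
$$G(s)=\int f(\kappa(s,\zeta))\chi(\zeta),\qquad \hat G(s)=\int f(\zeta+sa(\zeta))\chi(\zeta).$$
We have $G(0)=\hat G(0)$. The chain rule, with derivatives of $f$ taken as distributions, gives
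$$\hat G_s=\int\partial f(a)\chi,\qquad G_s-\hat G_s=\int\bar\partial f(\bar b)\chi,$$
$$G_{s\bar s}-\hat G_{s\bar s}=\int\Big(\partial^2f(a,b)+\bar\partial^2f(\bar a,\bar b)+\partial\bar\partial f(b,\bar b)+\partial f(b')+\bar\partial f(\bar b')\Big)\chi .$$
After integration by parts, each of the three integrals has the form $\int f\,\Gamma$. The function $\Gamma$ is $O(1/\rho)$, $O(\rho)$ and $O(1)$, respectively. It has integral zero, because the expressions vanish for constant $f$. By (3.4) and polarization,
$$\|\hat G_s\|\le C\lambda/\rho,\qquad\|G_s-\hat G_s\|\le C\lambda\rho,\qquad\|G_{s\bar s}-\hat G_{s\bar s}\|\le C\lambda, \tag{3.6}$$
where sesquilinear forms are measured with respect to $G(0)$. Since $\lambda\le C$, it follows that $R(G)\ge R(\hat G)-C\lambda\,G(0)$.

For fixed $\zeta$, the map $s\mapsto\phi^0(\zeta+sa(\zeta))$ is a holomorphic frame of $F$ along a holomorphic disc in $X$. By (3.5), this disc is centered at distance $O(\rho)$ from $z_0$ and has velocity $\eta+O(\rho|\eta|+|\beta|)$. The value of $\gamma$ on the velocity is therefore at least
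$$\gamma_{z_0}(\eta)-\delta_0(\rho)|\eta|^2-C|\beta|^2/\rho,$$
where $\delta_0(\rho)\to0$. Here we used the continuity of $\gamma$ and the inequality $2|\eta||\beta|\le\rho|\eta|^2+|\beta|^2/\rho$. Curvature bounds are preserved by integration, so this number times $G(0)$ is a lower bound for $R(\hat G)$. Hence
$$R(G)\ge\big(\gamma_{z_0}(\eta)-(C\lambda+\delta_0(\rho))|\eta|^2-C|\beta|^2/\rho\big)G(0).$$
The factor $e^{K|\sigma|}$ in (3.1) adds $K|\beta|^2/4\rho$ to the curvature. This proves (1) if $K$ is large.

By (1), $\log|\xi|^2_{g_t}$ is convex in $t$. It is bounded above as $t\to-\infty$, so it is increasing. Its limit is $\log|\xi|_g^2$, by upper semicontinuity and the sub-mean value inequality in $\zeta$. The remaining bounds in (2) and (3) follow from $\|G_s\|\le C\lambda/\rho$, which is a consequence of (3.6). ∎

*Proof of Theorem 1.2.* Let $h_k$ be the dual of $g_{t_0-k}$ and let $\lambda_k=\lambda(\cdot,t_0-k)$. Apply Proposition 3.2 and (3.2). ∎

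## 4. The choice of radius

In this section and the next, $\omega$ is Kähler and $\det g\not\equiv0$.

**Proposition 4.1.** *Let $\varepsilon>0$. For every sufficiently small $c>0$ there are a $1$-Lipschitz function $\ell:X\to[0,e^{t_0}]$ and an $(\varepsilon/c)\omega$-psh function $\tau$ with analytic singularities, smooth outside its polar set, such that $6e^\tau\le\ell$ and*
$$\lambda(x,t)\le Cc\quad\text{whenever }e^t<\ell(x). \tag{4.1}$$
*The constant $C$ is independent of $\varepsilon$ and $c$.*

*Proof.* Put
$$\Psi(x,t)=\log\frac{\det g_t}{\det g^0},\qquad\psi=\log\frac{\det g}{\det g^0}.$$
By Proposition 3.2, $\Psi(x,\log|\sigma|)$ is $C_0\omega$-psh for some $C_0>0$. Moreover $\Psi$ is convex in $t$, decreases to $\psi$ as $t\to-\infty$, and is $Ce^{-t}$-Lipschitz in $x$. In particular $\psi$ is qpsh, and $X_0=\{\psi>-\infty\}$ has full measure.

We first bound $\lambda$ by the slope of $\Psi$. Let $s\ge2$ and $t+s<t_0$. Since $g_{t+s}\ge g_t$, every eigenvalue of $g_{t+s}$ relative to $g_t$ is at most the relative determinant. The convexity of $M$ and (3.3) therefore give
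$$2s\,\lambda(x,t)\le\Psi(x,t+s)-\Psi(x,t)+C.$$
If $d(x,x')\le e^t$, replacing $x$ by $x'$ on the right changes only the constant. Thus
$$2\lambda(x,t)\le\partial_t\Psi(x',t+s)+C/s,\qquad d(x,x')\le e^t. \tag{4.2}$$

Next, consider Kiselman's transforms
$$\psi_c=\inf_{t<t_0}\big(\Psi(\cdot,t)-ct\big),\qquad c>0.$$
They dominate $\psi$, increase with $c$, and are $C_0\omega$-psh by (B). Let $\theta=(C_0+1)\omega$. By (C) the masses $m(\psi_c)$ are monotone in $c$, and they lie between $\int\omega^n$ and $\int\theta^n$. Hence
$$m(\psi_c)/m(\psi_{2c})\to1\quad\text{as }c\to0.$$
Fix $b>1$ with $\theta/b\le\varepsilon\omega/4$. For all small $c\le1/2$, (C) gives a $\theta$-psh function $w$ with $w+(b-1)\psi_{2c}\le b\psi_c$. Subtracting a constant from $w/b$, we get an $(\varepsilon/4)\omega$-psh function $u\le t_0$ with
$$u\le\psi_c-\psi_{2c}\quad\text{on }X_0 .$$

We claim that
$$\partial_t\Psi(x,t)\le2c\quad\text{if }x\in X_0\text{ and }ct<u(x). \tag{4.3}$$
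If the slope at $t$ exceeds $2c$, then by convexity the infimum defining $\psi_{2c}(x)$ can be taken over $t'\le t$. For such $t'$,
$$\Psi(x,t')-2ct'\ge\psi_c(x)-ct'\ge\psi_c(x)-ct.$$
Thus $u(x)\le\psi_c(x)-\psi_{2c}(x)\le ct$, which proves the claim.

Now define
$$\ell(x)=\sup_{x'\in X_0}\big(e^{(u(x')-1)/c}-d(x,x')\big).$$
This function is $1$-Lipschitz with values in $[0,e^{t_0}]$. If $e^t<\ell(x)$, there is $x'\in X_0$ such that the number $t'$ defined by $e^{t'}=e^t+d(x,x')$ satisfies $c(t'+1/c)<u(x')$. By (4.2) with $s=1/c$ and by (4.3), we get $\lambda(x,t)\le\lambda(x,t')\le Cc$. This is (4.1).

Finally, apply (D) to $u$ with $a=c/2$, and put $\tau=2v/c-L$ with $L>0$ large. Then $\tau$ is $(\varepsilon/c)\omega$-psh. If $t=\tau(x)$ is finite, (D) gives
$$\sup_{B(x,e^t)}u\ge ct+cL/2-C'.$$
The supremum is unchanged if it is taken only over points of $X_0$. Therefore
$$\ell(x)\ge e^{t}\big(e^{L/2-(C'+1)/c}-1\big)\ge6e^{\tau(x)}$$
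when $L$ is large. ∎

## 5. Construction of the approximating metrics, proof of Theorem 1.1

### 5.1. Positivity, proof of statements (1)–(3)

We define qpsh functions $\tau_k\le0$ recursively, starting with $\tau_0=0$. Given $\tau_{k-1}$, take a small $\varepsilon>0$. Choose $c\le\varepsilon$ so small that Proposition 4.1 applies, that $c\,dd^c\tau_{k-1}\ge-\varepsilon\omega$, and that the bound $Cc$ in (4.1) is at most $1/(8rk)$. With $\ell,\tau$ from that proposition, let
$$\tau_k=\tau_{k-1}+\tau-L,$$
where $L\ge k$ is so large that $-L<t_0$ and $\delta(-L)\le c$.

The function $\tau_k$ is smooth outside its polar set $Z_k$, which is a proper subvariety. Moreover
$$\tau_k\le\min(\tau_{k-1},\tau,-L),\qquad dd^c\tau_k\ge-\frac{2\varepsilon}c\omega,\qquad A\lambda(x,\tau_k(x))+\delta(\tau_k(x))\le Cc .$$
Outside $Z_k$ we define the smooth hermitian metric
$$h_k^*(x)=g_{\tau_k(x)}(x).$$

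Let $\Phi(\xi,t)=\log|\xi|^2_{g_t}$. Near a point $x_0\notin Z_k$, choose a holomorphic function $w$ such that $\tau_k-\operatorname{Re}w$ vanishes to second order at $x_0$. On the fiber over $x_0$,
$$dd^c\Phi(\xi,\tau_k)=dd^c\Phi(\xi,\operatorname{Re}w)+\partial_t\Phi\;dd^c\tau_k\ \ge\ \gamma-Cc\,\omega-Cc\,\frac{2\varepsilon}c\,\omega\ \ge\ \gamma-3C\varepsilon\omega .$$
Here we used Proposition 3.2(1) with $\sigma=e^w$, and both inequalities in Proposition 3.2(2). Since $C$ is independent of $\varepsilon$ and $k$, we may arrange that $3C\varepsilon\le1/k$.

By monotonicity in $t$, we have $g\le h_k^*\le g_{-L}$, and $h_k^*\le h_{k-1}^*$ for $k\ge2$. Lemma 2.1 extends $h_k^*$, its curvature bound and these inequalities across $Z_k$. Thus $h_k^*$ decreases to $g$ everywhere, which proves (2) and (3).

Since $\partial_t\Phi$ is bounded, $h_k^*$ dominates a positive multiple of $e^{C\tau_k}g^0$. Statement (1) now follows from the Łojasiewicz inequality.

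### 5.2. Singularities, proof of statement (4)

**Lemma 5.1.** *If $\lambda(x,t)\le1/(8rk)$, then the mean of $e^{k(\Psi(x,t)-\psi)}$ over $B(x,e^t)$ is bounded by a constant $C_k$ independent of $x$ and $t$.*

*Proof.* Let $S(\zeta)$ be the hermitian endomorphism of $(F_x,g_t)$ representing the form $|P_{e^t\zeta}\xi|_g^2$. With the invariant probability measure on the unit sphere, the Gaussian integral gives $(\det S)^{-1}=\int\langle S\xi,\xi\rangle^{-r}d\xi$. By Hölder's inequality and (3.3),
$$\int_{\mathbb B}(\det S)^{-k}\le\int\!\!\int_{\mathbb B}\langle S(\zeta)\xi,\xi\rangle^{-rk}\,d\zeta\,d\xi\le C_k .$$
Furthermore $\log\det S(\zeta)=\psi(x(e^t\zeta))-\Psi(x,t)+O(1)$. By our choice of metric on $T$, the image of Lebesgue measure on $\mathbb B$ under $\zeta\mapsto x(e^t\zeta)$ dominates a fixed multiple of the normalized volume of $B(x,e^t)$. ∎

Fix $k$ and the corresponding function $\ell$. Constants may now depend on $k$. The set $\Omega=\{\ell>0\}$ contains $X\setminus Z_k$. Since $\ell$ is $1$-Lipschitz, Vitali's lemma gives a cover of $\Omega$ by balls $B_j=B(x_j,e^{t_j})$, with $e^{t_j}=\ell(x_j)/4$, whose doubles have bounded overlap.

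On $2B_j$ we have $e^{\tau_k}\le\ell/6\le e^{t_j}$. Let $H_j$ be the dual of $g_{t_j}(x_j)$, extended to $2B_j$ as a constant matrix in one of the fixed frames. Proposition 3.2(3) gives $g\le h_k^*\le g_{t_j}\le CH_j^*$ on $2B_j$. With $q_j=e^{\Psi(x_j,t_j)-\psi}$, a comparison of determinants yields
$$C^{-1}H_j\le h_k\le h\le Cq_jH_j,\qquad \det h/\det h_k\le Cq_j\quad\text{on }2B_j. \tag{5.1}$$

Let $m\le k$ and let $s$ be a holomorphic section of $E^{\otimes m}$ on $2B_j$. We use the same letters for the induced metrics on $E^{\otimes m}$. By (5.1), Lemma 5.1 and the sub-mean value inequality,
$$\int_{B_j}|s|^2_h\le C\operatorname{vol}(B_j)\sup_{B_j}|s|^2_{H_j}\le C\int_{2B_j}|s|^2_{H_j}\le C\int_{2B_j}|s|_{h_k}^2 . \tag{5.2}$$
Near a point of $\Omega$, the metric $h^{\otimes m}$ is integrable, so all germs belong to both sheaves. If $x\notin\Omega$, then $\ell(x_j)\le d(x_j,x)$. Hence the balls $2B_j$ that meet a small enough neighborhood of $x$ lie in any prescribed neighborhood of $x$. Summing (5.2) gives $\mathcal E(h_k^{\otimes m})_x\subset\mathcal E(h^{\otimes m})_x$. The opposite inclusion follows from $h_k\le h$.

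Summing the estimate of Lemma 5.1 shows that $q=\det h/\det h_k$ lies in $L^k(X)$. These quotients decrease to $1$ almost everywhere as $k\to\infty$, so they converge to $1$ in every $L^p$.

Finally, $g\le h_k^*\le qg$. If $\log|\cdot|_g^2$ has Lelong number $\nu$ at $\xi\neq0$, then the integral of $|\cdot|^{2k}_{h_k^*}$ over a ball of radius $\rho$ about $\xi$ in the total space is $O(\rho^{2k\nu})$. The sub-mean value inequality gives
$$\nu(h,x)-(n+r)/k\le\nu(h_k,x)\le\nu(h,x).$$
This completes the proof of Theorem 1.1. ∎

## 6. Gluing along subvarieties, proof of Theorem 1.3

We follow the induction in [P, DP], using sums of metrics in place of regularized maxima.

**Proposition 6.1.** *Let $Z\subset V\subseteq X$ be subvarieties such that $V\setminus Z$ is smooth. Assume that $F$ has a smooth strictly $\gamma$-negative metric $g_Z$ near $Z$. Assume also that $F|_{V\setminus Z}$ has a smooth strictly $\gamma$-negative metric $g$ that is bounded above. Then $F$ has a smooth strictly $\gamma$-negative metric near $V$.*

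*Proof.* Choose $\varepsilon>0$ such that both metrics are $(\gamma+2\varepsilon\omega)$-negative. Let $\varphi$ be an $\varepsilon\omega$-psh function that is smooth outside $Z$ and has logarithmic poles along $Z$, see [DP, Lemma 2.1]. Let $\theta$ be a cutoff function that equals $1$ near $Z$ and is supported in the domain of $g_Z$.

We use two smooth functions on $\mathbf R$. The function $\vartheta$ is increasing, vanishes exactly on $(-\infty,0]$, and equals $1$ on $[1,\infty)$. The function $\kappa$ is convex, vanishes on $(-\infty,-1]$, has bounded derivative, and satisfies $\kappa''\ge1$ on $[0,1]$. On $V\setminus Z$ put
$$g'=g_1+g_2,\qquad g_1=\vartheta(\varphi+L)^2e^\varphi g,\qquad g_2=\delta\,\theta\,e^{\kappa(\varphi+L)/L^2}g_Z .$$

Choose $\delta>0$ so small that $e^\varphi g+\delta\theta g_Z$ is strictly $\gamma$-negative on the closure of $V\cap\{0<\theta<1\}$. On this set $g'$ converges to that metric in $C^2$ as $L\to\infty$. Outside the support of $\theta$ we have $g'=e^\varphi g$ for large $L$.

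It remains to consider the interior of $\{\theta=1\}$. For large $L$ we have there
$$dd^c\log g_2\ge\gamma+\varepsilon\omega+L^{-2}\kappa''(\varphi+L)\,d\varphi\wedge d^c\varphi .$$
So $g'$ is strictly $\gamma$-negative except possibly where $0<\varphi+L<1$. On that set, with $\omega_1=\omega+d\varphi\wedge d^c\varphi$,
$$dd^c\log g_1\ge\gamma-C\vartheta^{-2}\omega_1,\qquad g_1\le C\vartheta^2e^{-L}g_2,$$
where $C$ is independent of $L$. By (2.1),
$$g'\,(dd^c\log g'-\gamma)\ge(L^{-2}-Ce^{-L})\,g_2\,\omega_1 .$$
For large $L$, the metric $g'$ is therefore strictly $\gamma$-negative on $V\setminus Z$. It equals $\delta g_Z$ near $Z$.

Extend $g'$ to a smooth metric near $V$ that still equals $\delta g_Z$ near $Z$. Let $\phi\ge0$ be a function patched together from sums of squared moduli of local generators of the ideal of $V$. At points of $V$ we have $dd^c\phi\ge0$, and along $V\setminus Z$ its kernel is the tangent space of $V$. By compactness, for large $L'$ the metric $e^{L'\phi}g'$ is strictly $\gamma$-negative in all directions at all points of $V$, and hence near $V$. ∎

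*Proof of Theorem 1.3.* We may assume that $\omega$ is a Hodge form. Suppose that $h$ is smooth with $\Theta_h\ge\varepsilon\omega$, and let $\mu:\tilde V\to V$ be a projective resolution. The class of $\mu^*\omega$ is big, so $\varepsilon\mu^*\omega+dd^c\varphi$ dominates a Kähler form for some qpsh $\varphi$. Then $e^{-\varphi}\mu^*h$ is strictly positive.

For the converse we show, by induction on $d$, that $F$ has a smooth strictly $0$-negative metric near every subvariety $V$ of dimension $d$. This is clear for $d=0$. For $d>0$, apply Theorem 1.1 on resolutions of the $d$-dimensional components of $V$. We obtain a subvariety $Z\subset V$ of dimension less than $d$ such that $V\setminus Z$ is smooth and $F|_{V\setminus Z}$ has a smooth strictly $0$-negative metric that is bounded above. The induction hypothesis for $Z$ and Proposition 6.1 give the claim for $V$. The case $V=X$ is the theorem. ∎

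## 7. Analytic singularities on surfaces, proof of Theorem 1.4

We modify $F$ along the singular curves by elementary transformations. The following lemma says when this is possible.

**Lemma 7.1.** *Let $g$ be a $\gamma$-negative metric, with $\det g\not\equiv0$, on a bundle $F$ over a surface. Let $\Sigma$ be a smooth compact connected curve, and let $W\subset F|_\Sigma$ be a nonzero semistable subbundle of slope $\mu(W)$. Let $F_W\supset F$ be the locally free sheaf of sections with at most a simple pole along $\Sigma$ and polar part in $W$. If $g$ is not locally bounded above on $F_W$, then*
$$\mu(W)\le|\Sigma^2|-\int_\Sigma\gamma .$$

*Proof.* Choose finitely many charts $(x,s)$, indexed by $\alpha$, in which $\Sigma=\{s=0\}$. In them choose compact discs $K_\alpha\subset\Sigma$ whose interiors cover $\Sigma$. Lift a frame of $W$ in each chart to holomorphic sections $\xi^\alpha_j$ of $F$. For a large constant $K$, the functions
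$$\phi_\alpha=\log\sum_j|\xi_j^\alpha|_g^2+K(|x|^2+|s|^2)$$
are psh. Let $c(t)$ be the maximum of $\phi_\alpha$ over $x\in K_\alpha$, $|s|\le e^t$ and all $\alpha$. This is a convex increasing function of $t$. Let $2a\ge0$ be its limiting slope at $-\infty$.

We have $c(t)\le2at+O(1)$. If $a\ge1$, the sections $\xi_j^\alpha/s$ are bounded, contrary to the hypothesis. Thus $a<1$, and as $t\to-\infty$,
$$e^{2t-c(t)}\to0,\qquad c(t+t')-c(t)\to2at'\quad\text{for each }t'\in\mathbf R. \tag{7.1}$$

Consider the qpsh functions
$$u_{\alpha,t}(x,w,v)=\log\Big|\sum_jv_j\xi_j^\alpha(x,e^tw)\Big|_g^2-c(t).$$
Two lifts of a section of $W$ differ by a section of norm $O(|s|)$. By (7.1), the functions $e^{u_{\alpha,t}/2}$ thus agree on overlaps up to $o(1)$. The relevant changes of coordinates converge to those of the total space of $N_\Sigma\oplus W$, where $N_\Sigma$ is the normal bundle. Also by (7.1), the $u_{\alpha,t}$ are locally uniformly bounded above.

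Along a subsequence they therefore converge to a function $u$ on $N_\Sigma\oplus W$. It is not identically $-\infty$, by Hartogs' lemma and the definition of $c(t)$. It satisfies $dd^cu\ge\gamma|_\Sigma$ and, by (7.1),
$$u\le a\log|w|^2+\log|v|^2+O(1)\quad\text{for all }w.$$
By Liouville's theorem, $u-a\log|w|^2$ is independent of $w$. Measuring $w$ with a smooth metric on $N_\Sigma$, we obtain a singular metric on $\mathcal O_{\mathbf P(W^*)}(1)$ with curvature at least $\gamma|_\Sigma+a\,c_1(N_\Sigma)$.

Since $W^*$ is semistable, the class of $\mathcal O_{\mathbf P(W^*)}(1)$ minus $b$ fibers is pseudoeffective only if $b\le\mu(W^*)$ [Mi, Theorem 3.1]. Hence $\int_\Sigma\gamma+a\Sigma^2\le-\mu(W)$. ∎

*Proof of Theorem 1.4.* By Theorem 1.1 we may assume that $g$ is smooth outside a proper subvariety $Z$. Fix $\varepsilon>0$ and put $\gamma'=\gamma-\varepsilon\omega$. We must approximate $g$ by $\gamma'$-negative metrics with analytic singularities.

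Let $\pi_1:X_1\to X$ be a sequence of blowups such that $\pi_1^{-1}Z$ and the exceptional curves lie in a simple normal crossing divisor $\sum D_i$. There is a qpsh function $\varphi_1\le0$, smooth outside the exceptional curves and arbitrarily small in $L^1$, such that $\varepsilon\pi_1^*\omega+dd^c\varphi_1$ dominates a positive multiple $\omega_1$ of a Hodge form.

Choose an integer $b$ with $b\int_{D_i}\omega_1>|D_i^2|$ for all $i$. By Kawamata's covering theorem [Laz, Proposition 4.1.12], there is a finite map $\pi_2:\tilde X\to X_1$ from a smooth surface such that $\pi_2^*D_i=b\tilde D_i$, where the $\tilde D_i$ are smooth and $\tilde D=\sum\tilde D_i$ has normal crossings. Since $\pi_2$ is finite, $\tilde\omega=\pi_2^*\omega_1+dd^c\varphi_2$ is Kähler for some arbitrarily small smooth $\varphi_2$.

If a component $\Sigma$ of $\tilde D_i$ has degree $d$ over $D_i$, then
$$|\Sigma^2|=\frac db|D_i^2|<d\int_{D_i}\omega_1=\int_\Sigma\tilde\omega. \tag{7.2}$$
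Let $\pi=\pi_1\circ\pi_2$. The metric $\tilde g=e^{\pi_2^*\varphi_1+\varphi_2}\pi^*g$ is $(\pi^*\gamma'+\tilde\omega)$-negative and smooth outside $\tilde D$.

Consider locally free sheaves $\tilde F\supset\pi^*F$ that equal $\pi^*F$ outside $\tilde D$ and on which $\tilde g$ is bounded above. The vanishing orders of $\det\pi^*F\to\det\tilde F$ are bounded by the Lelong numbers of $\log\det\tilde g$. So there is a maximal such $\tilde F$, and $\tilde g$ extends to it by Lemma 2.1.

Apply Lemma 7.1 to the first step of the Harder–Narasimhan filtration of $\tilde F|_\Sigma$. By maximality and (7.2),
$$\mu_{\max}(\tilde F|_\Sigma)<-\int_\Sigma\pi^*\gamma'$$
for every component $\Sigma$ of $\tilde D$. As in [CF], it follows that $\tilde F|_\Sigma$ has a smooth strictly $\pi^*\gamma'$-negative metric. Indeed, refine the filtration so that its quotients are stable. Each quotient has such a metric, by the Narasimhan–Seshadri theorem and a conformal change. Rescaling these metrics by constants makes the second fundamental forms arbitrarily small.

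Proposition 6.1, applied to $\tilde D$ and its nodes, gives a smooth strictly $\pi^*\gamma'$-negative metric $g_D$ on $\tilde F$ near $\tilde D$. Let $\theta$ be a cutoff function supported in its domain and equal to $1$ near $\tilde D$. For small $\delta>0$, the metric
$$\hat g=\tilde g+\delta\theta g_D$$
is $\pi^*\gamma'$-negative and comparable to a smooth metric on $\tilde F$. Let $g'$ be the mean of $\hat g$ over the sheets of $\pi$, extended to $X$ by Lemma 2.1. It is $\gamma'$-negative, and it is close to $g$ in $L^1$ if $\varphi_1,\varphi_2$ and $\delta$ are small.

It remains to see that $g'$ has analytic singularities. The bundle $\tilde F^*$ is Griffiths positive on every curve contracted by $\pi$, so it is $\pi$-ample. Over the preimage of a small open set $U\subset X$ there are thus finitely many holomorphic functions $f_j$ on $\tilde F$, homogeneous of some degree $m$, with no common zeros outside the zero section. After shrinking $U$, $|\xi|^m_{\hat g}$ is comparable to $\max_j|f_j(\xi)|$.

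Let $f_{j,l}$, $1\le l\le\deg\pi$, be the elementary symmetric functions of $f_j$ over the sheets of $\pi$. They are locally bounded, so they extend holomorphically to $F|_U$. The maximum of $|f_j|$ over the sheets is comparable to $\max_l|f_{j,l}|^{1/l}$. With $q=(\deg\pi)!$ we conclude that
$$\log|\xi|^2_{g'}=\frac1{mq}\log\sum_{j,l}\big|f_{j,l}^{\,q/l}\big|^2+O(1).\qquad∎$$

## 8. Remarks and examples

**Example 8.1.** Let $E=\mathcal O(\Sigma)$, where $\Sigma$ is a $(-1)$-curve on a surface, and let $h$ be the metric with curvature $[\Sigma]$. Since $E$ has negative degree on $\Sigma$, it has no smooth metrics with arbitrarily small negative curvature. Hence neither the sets $Z_k$ in Theorem 1.1 nor the term $A\lambda_k$ in Theorem 1.2 can be omitted.

**Example 8.2.** Ample bundles on smooth curves are Griffiths positive [CF]. Theorem 1.3 thus shows that a bundle on a projective surface is Griffiths positive if and only if it is ample and has a strictly positive singular hermitian metric. For instance, an ample bundle on a surface is Griffiths positive if it receives a generically surjective morphism from a Griffiths positive bundle. In the other direction, the ample bundles of [DX, OA] carry no strictly positive singular hermitian metric, although $\mathcal O_{\mathbf P(E)}(1)$ has a smooth positive metric.

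**Remark 8.3.** Three features of the rank one theory remain unproved in higher rank. First, the Kähler assumption in Theorem 1.1 enters through the masses in Proposition 4.1, and we do not know whether it can be removed. Second, our construction does not show that $Z_k$ can be chosen inside $\{\nu(h,\cdot)>0\}$. Third, we do not know whether Theorem 1.4 holds in dimension at least three.
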